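# Counting split reductions of ordinary abelian surfaces over function fields of every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula for the ordinary intersections of a generically ordinary curve in $\mathcal A_2\otimes\overline{\mathbb F}_p$ with the Humbert surface of discriminant $D$. The prime $p$ is arbitrary and may divide $D$. Bad reduction and real multiplication ramified at $p$ are allowed. We deduce lower bounds for the number of split fibres. The main tool is an exact formula for the average intersection multiplicity at a supersingular point.

## 1. Introduction

### Previous results

Maulik, Shankar and Tang [MST1], extending Chai–Oort [CO, Prop. 7.3], proved the following for $p\ge5$ and a generically ordinary curve in $\mathcal A_2\otimes\overline{\mathbb F}_p$.

- If the curve is projective and lies in no special divisor $Z(m)$, then infinitely many fibres are non-simple.
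- If it lies in some $Z(m)$ with $p\nmid m$, then infinitely many fibres are isogenous to squares of elliptic curves.

They treated orthogonal Shimura varieties in [MST2], and Tayou [Ta] allowed bad reduction. Non-ordinary families in odd characteristic are studied in [Ji] and [JSY].

The strongest result I know for ordinary families is due to Jiang and Shankar [JS]; see also Huang [Hu]. Suppose that $p>2$, that the lattice defining the Shimura variety is self-dual at $p$, and that the curve lies in no special divisor. Then the curve meets $Z(m)$ outside any given finite set for every sufficiently large $m$ prime to $p$.

These are existence theorems. For abelian surfaces we remove their restrictions at $p$ and count the intersections. We do not treat higher-dimensional Shimura varieties.

### New results

Let $p$ be **any** prime, $k=\overline{\mathbb F}_p$, and $C$ a smooth connected projective curve over $k$, with generic point $\eta$ and function field $K$. Let $(A,\lambda)$ be a principally polarized ordinary abelian surface over $K$. After a finite extension, assume that $A$ is semistable and that all its geometric endomorphisms are defined over $K$. We consider two cases:

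- **(I)** $\operatorname{End}(A)=\mathbb Z$.
- **(II)** $\operatorname{End}(A)\otimes\mathbb Q$ is a real quadratic field, in which $p$ may ramify, or is $\mathbb Q\times\mathbb Q$.

The other non-isotrivial cases are elementary and are included in Corollary 3. Points called ordinary or supersingular are understood to have good reduction. Implied constants may depend on $A$ and $\varepsilon$.

For a point $P$ of good reduction, put
$$L_P=\operatorname{NS}(A_P)/\mathbb Z\lambda,\qquad \Delta(v)=(v\cdot\lambda)^2-2\,v\cdot v .$$
The form $\Delta$ is positive definite. If $v$ is viewed as a self-adjoint endomorphism, $\Delta(v)$ is the discriminant of $\mathbb Z[v]$. The divisor $Z(m)$ corresponds to $\Delta=4m$. Primitive classes with $\Delta=d^2$ correspond to elliptic subgroups of degree $d$ [Ka].

We have $L_\eta=0$ in case (I) and $L_\eta=\mathbb Zv_0$ in case (II). Call $D>0$ *admissible* if $D\equiv0,1\pmod 4$ and $D\notin\Delta(L_\eta)$. If $t$ is a uniformizer at $P$, let $i_P(v)$ be the supremum of the $j$ such that $v$ lifts modulo $t^j$. Our counting function is
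$$N(D)=\sum_{P\text{ ordinary}}\ \sum_{\substack{v\in L_P\text{ primitive}\\ \Delta(v)=D}}i_P(v).$$

Let $\mathcal B$ be $\mathbb Z_p^3$ with the form $b^2-4ac$. We attach to each $P\in C(k)$ a seminorm $\|\cdot\|_P$ on $\mathcal B$. For supersingular $P$ it is defined in Theorem 5, and measures the poles at $P$ of the crystalline Tate classes of the generic fibre. For all other $P$, put
$$\|(a,b,c)\|_P=\kappa\, h_P\,|a|_p,\qquad \kappa=\frac{p+1}{p(p-1)},$$
where $h_P$ is the order of the Hasse invariant at $P$. Let $m(D)$ be the mean of $\sum_P\|u\|_P$ over the primitive $u\in\mathcal B$ of discriminant $D$. These $u$ form one $\mathrm{GL}_2(\mathbb Z_p)$-orbit, and we use its invariant measure. Write $\chi_D$ for the Kronecker symbol $\left(\frac D\cdot\right)$.

**Theorem 1.** *As $D\to\infty$ through admissible integers,*
$$N(D)=\frac{60}{\pi^2}\cdot\frac{p\,(p^2-\chi_D(p))}{(p^2+1)(p-\chi_D(p))}\,L(2,\chi_D)\,m(D)\,D^{3/2}+E(D),$$
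*where $E(D)=O(D^{1+\varepsilon})$ in case (I) and $E(D)=o(D^{3/2})$ in case (II). The function $m(D)$ lies between two positive constants.*

The next two statements count without multiplicities.

**Theorem 2.**

(a) *In case (I), for every sufficiently large $D\equiv0,1\pmod4$ there are $\asymp D^{3/2}$ pairs $(P,v)$ with $P$ ordinary and $v\in L_P$ primitive of discriminant $D$. They lie over $\gg D^{5/4-\varepsilon}$ distinct points. In particular, for every large $d$, there are $\gg d^{5/2-\varepsilon}$ ordinary fibres containing an elliptic curve of degree exactly $d$.*

(b) *In case (II), the number of ordinary $P$ having a class $v\in L_P\setminus L_\eta$ with $\Delta(v)\le X^2$ is $\asymp X^4$ for large $X$. Each such $A_P$ is isogenous to the square of an elliptic curve.*

**Corollary 3.** *Let $A_0$ be any non-isotrivial ordinary abelian surface over any global function field. For large $n$, there are $\gg n^{1/3}$ places of degree at most $n$ where $A_0$ has good, ordinary, geometrically non-simple reduction. If the geometric endomorphism ring of $A_0$ is not $\mathbb Z$, the same holds for reductions geometrically isogenous to the square of an elliptic curve.*

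### Method

The comparison of local and global intersection numbers, and the use of the Hasse invariant to distribute the global term, come from [MST1]. We replace the decay estimates of that paper by an identity, Theorem 5. Its proof uses equations modelled on Zink's displays [Zi] and a lattice argument of Ogus [Og]. The use of generic Serre–Tate parameters and of D'Addezio's theorem to control formal endomorphisms follows ideas in [JS].

## 2. The crystal of a formal branch

Put $R=k[[t]]$, $R_j=R/t^j$, $W=W(k)$, $S=W[[t]]$ and $S_j=S/t^j$. Let $\sigma$ be the Frobenius lift with $\sigma(t)=t^p$. In §§2–3, $A$ is any principally polarized abelian surface over $R$ with ordinary generic fibre.

Choose a basis $\alpha_1,\alpha_2,\beta_1,\beta_2$ of $H^1_{\rm cris}(A/S)$ such that the $\beta_i$ lift a basis of the Hodge filtration and $\lambda=\alpha_1\wedge\beta_1+\alpha_2\wedge\beta_2$. Frobenius is then $\gamma\operatorname{diag}(1,1,p,p)\sigma$ with $\gamma\in\mathrm{Sp}_4(S)$. Write elements of $M=H^2_{\rm cris}(A/S)$ as
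$$(z,x,y)=z\,\alpha_1\wedge\alpha_2+\sum x_{ij}\,\alpha_i\wedge\beta_j+y\,\beta_1\wedge\beta_2 .$$
The intersection pairing on $M$ is perfect, also for $p=2$, and
$$\Delta(z,x,y)=(x_{11}-x_{22})^2+4x_{12}x_{21}+4zy. \tag{1}$$
Frobenius divided by $p$ is
$$\Phi(z,x,y)=g\,(\sigma z/p,\ \sigma x,\ p\,\sigma y),\qquad g=\wedge^2\gamma .$$
The entry $g_{11}$ reduces modulo $p$ to the Hasse invariant $\mathrm{Ha}$. Put $h=\operatorname{ord}_t\mathrm{Ha}$.

Set
$$M_0=M/tM,\qquad M'=M_0\cap\Phi^{-1}M_0=pW\oplus W^5,\qquad \Lambda=M_0^{\Phi=1}\subset M'.$$
Each $v\in\Lambda$ has a unique $\Phi$-invariant lift $\tilde v\in W[1/p][[t]]^6$, because $\Phi$ is $t$-adically contracting. Define $i(v)$ to be the least $j$ such that the coefficient of $t^j$ in $\tilde v$ is not in $M'$, or $\infty$ if there is none. The sets $\{i\ge j\}$ are open submodules of $\Lambda$.

**Lemma 4.**

(a) *$\tilde v$ is integral modulo $t^{p\,i(v)}$.*

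(b) *A class $v\in\operatorname{NS}(A_k)$ lifts to $R_j$ if and only if $j\le i(v)$.*

(c) *If $h<i(v)<\infty$, then $i(pv)=p\,i(v)+h$.*

*Proof.* Part (a) follows from $\tilde v=\Phi\tilde v$.

For (b), suppose a line bundle over $R_j$ lifts $v$. The map $S_{j+1}\to R_j$ is a $p$-torsion-free divided power thickening. The crystalline Chern class in $M/t^{j+1}M$ is $\Phi$-invariant, so it equals $\tilde v$ modulo $t^{j+1}$. The obstruction to lifting to $R_{j+1}$ is the image of this class in $H^2(A_{R_{j+1}},\mathcal O)$ ([Og, §1], [BO, §3]). That image is $z$ modulo $(p,t^{j+1})$. Now use induction on $j$.

For (c), put $i=i(v)$. By (a), $p\tilde v=g(\sigma z,p\sigma x,p^2\sigma y)$ is integral modulo $t^{p^2i}$. Its first coordinate is $\mathrm{Ha}\cdot z^p$ modulo $p$, which has order $h+pi<p^2i$. ∎

## 3. An exact local formula

Let $\Omega$ be an algebraic closure of $k((t))$, and map $S$ to $W(R)\subset W(\Omega)$ by $t\mapsto[t]$. Put $U=(M\otimes W(\Omega))^{\Phi=1}$. Over an algebraically closed field, an ordinary Dieudonné module has a symplectic basis in which $\gamma=1$. Hence $U\cong M_2(\mathbb Z_p)$, with $\lambda=1$ and $u\cdot u=2\det u$, and $U/\mathbb Z_p\lambda\cong\mathcal B$.

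For a Witt vector $w=(w_0,w_1,\dots)$ over a valued field, put $\nu_0(w)=0$ and
$$\nu_n(w)=\max\Big(0,\ \max_{r<n}\,(-p^{-r}\operatorname{ord}w_r)\Big).$$
Equivalently, $\nu_n(w)$ is the least $\operatorname{ord}\tau\ge0$, with $\tau$ in an algebraic closure, such that $[\tau]w$ is integral in $W_n$. For a tuple, take the maximum over its entries. Then $\nu_n$ is ultrametric and invariant under invertible integral matrices. Moreover
$$\nu_n(Fw)=p\nu_n(w),\qquad \nu_n(Vw)=\nu_{n-1}(w)/p,\qquad \nu_n(pw)=\nu_{n-1}(w).$$

**Theorem 5.** *Suppose $A_k$ is supersingular. Then $\|u\|=\lim_n p^{-n}\nu_n(u)$ is a finite, nonzero seminorm on $U/\mathbb Z_p\lambda$. Give $\Lambda$ the Haar measure of mass $[\Lambda^\vee:\Lambda]^{-1/2}$, and give $U$ and $\mathbb Z_p^6$ mass one. For every residue class $I\subset\mathbb Z_p$ modulo a power of $p$,*
$$\int_{\substack{v\in\Lambda\\ \Delta(v)\in I}}i(v)\,dv+\int_{\substack{u\in U\\ \Delta(u)\in I}}\|u\|\,du=\frac h{p-1}\operatorname{vol}\{w\in\mathbb Z_p^6:\Delta(w)\in I\}, \tag{2}$$
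*where $\Delta$ is given on $\mathbb Z_p^6$ by (1).*

*Proof.* Take $n\ge1$ so large that $I$ is a union of classes modulo $p^n$. We prove an identity at level $n$ and pass to the limit.

**Step 1: a universal scheme.** Let $B$ be the $k$-scheme representing $\mathrm{Sp}_4(W_n(-))$. As a variety it is the product of $\mathrm{Sp}_4$ and an affine space, so it is smooth and $\mathcal O(B)$ is factorial. The locus $\mathrm{Ha}=0$ is irreducible, being the inverse image of the Schubert divisor of the Lagrangian Grassmannian.

Define a group scheme $\mathcal Z\subset B\times W_n^6$ over $B$ by the $6n$ equations
$$\Theta(a,x,y):=g\,(a,Fx,pFy)-(Va,x,y)=0 .$$
Via $z=Va$, the points of a geometric fibre form the kernel of $\Phi-1:M'/p^nM'\to M_0/p^nM_0$ for the corresponding crystal. When $\mathrm{Ha}\ne0$, this kernel is $M_2(\mathbb Z/p^n)$.

The differential of $\Theta$ along a fibre is $(a,x,y)\mapsto g(a,0,0)-(Va,x,y)$. On $\operatorname{Lie}W_n$, the map $V$ is the shift and $g_{11}$ acts diagonally by powers of $\mathrm{Ha}$. So the differential is bijective if $\mathrm{Ha}\ne0$. If $\mathrm{Ha}=0$, its image is the hyperplane on which the zeroth Witt component of the first coordinate vanishes.

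Thus the fibres are étale where $\mathrm{Ha}\ne0$, and have one-dimensional Lie algebra elsewhere. It follows that $\dim\mathcal Z\le\dim B$. Hence $\mathcal Z$ is a complete intersection of pure dimension $\dim B$.

At every geometric point of $\mathcal Z$, the element $\Delta(Va,x,y)\in W_n$ is fixed by Frobenius, so it lies in $\mathbb Z/p^n$. The condition $\Delta\in I$ therefore defines an open and closed subscheme $\mathcal Z_I$.

**Step 2: a resultant.** Consider a solution of $\Theta=0$ over a valued field, with $\gamma$ integral. Since $g$ is invertible,
$$\max\big(\nu_n(a),\,p\nu_n(x),\,p\nu_{n-1}(y)\big)=\max\big(\nu_{n-1}(a)/p,\,\nu_n(x),\,\nu_n(y)\big).$$
If this number is positive, the first two entries on the right are smaller than it. So in all cases
$$\nu_n(y)=\max\big(\nu_n(a),\,p\nu_n(x),\,p\nu_{n-1}(y)\big). \tag{3}$$
Put $\xi=y_{n-1}$, the last Witt component of $y$. By (3), the pole order of $\xi$ is $p^{n-1}\nu_n(y)$, and the solution is integral whenever $\xi$ is. Also, for $u\in U$ we have $\nu_n(u)=\nu_n(y)$, and $p^{-n}\nu_n(u)$ is nondecreasing in $n$.

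By the valuative criterion, the affine morphism $\mathcal Z_I\to B\times\mathbb A^1$ given by $\xi$ is finite. So $\mathcal O(\mathcal Z_I)$ is a Cohen–Macaulay module of codimension one over the regular ring $\mathcal O(B)[\xi]$. By Auslander–Buchsbaum, it is locally the cokernel of a square matrix. Its zeroth Fitting ideal is therefore invertible, and has a generator $f\in\mathcal O(B)[\xi]$.

Fitting ideals commute with base change. At a geometric point of $B$ with $\mathrm{Ha}\neq0$, the polynomial $f$ thus becomes a nonzero multiple of $\prod_u(\xi-\xi(u))$, where $u$ runs over the fibre of $\mathcal Z_I$. The number of factors is independent of the point. Hence the leading coefficient of $f$ vanishes only on the irreducible divisor $\mathrm{Ha}=0$. Its divisor is $e_n\operatorname{div}(\mathrm{Ha})$, with $e_n$ depending only on $p$, $n$ and $I$.

Now specialize to any $\gamma\in\mathrm{Sp}_4(S)$ with $h<\infty$, and compute the valuation of $f$ in the discrete valuation ring $R[\xi]_{(t)}$ in two ways. It is the length of the localized module. By Gauss's lemma, it is also $e_nh$ minus the sum of the pole orders of the roots. This gives
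$$\sum_\Gamma\mu(\Gamma)\deg(\xi|_\Gamma)+p^{n-1}\sum_{\substack{u\in U/p^n\\ \Delta(u)\in I}}\nu_n(u)=e_nh. \tag{4}$$
Here $\Gamma$ runs over the reduced one-dimensional components of the special fibre of $\mathcal Z_{I,R}$, and $\mu(\Gamma)$ is the length of the local ring of $\mathcal Z_{I,R}$ at the generic point of $\Gamma$.

Multiply (4) by $p^{1-6n}$. The second term becomes $\int_{\Delta\in I}p^{-n}\nu_n(u)\,du$, which tends to $\int_{\Delta\in I}\|u\|\,du$ by monotone convergence. It remains to find the limits of the other two terms.

**Step 3: the constant $e_n$.** We apply (4) to one test matrix. Let $\gamma$ fix $\alpha_2,\beta_2$ and send $\alpha_1\mapsto t\alpha_1+\beta_1$ and $\beta_1\mapsto-\alpha_1$. Then $h=1$, and the equations are
$$x_{ii}=Fx_{ii},\qquad x_{21}=-a,\quad Va=[t]a-Fa,\qquad y=Fx_{12},\quad [t]Fx_{12}=x_{12}+pF^2x_{12}.$$
At $t=0$ they force $y=0$, so there are no components $\Gamma$.

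The unimodular lattice $U$ is the sum of the plane with coordinates $x_{11},x_{22}$ and two dual isotropic lines. One line lies in the $(z,x_{21})$-plane and the other in the $(x_{12},y)$-plane. For a generator of the latter, put $b_n=\nu_n(x_{12})$. Its zeroth component is a nonzero root of $tX^p=X$, so $b_n\ge b_1=1/(p-1)$.

For $n\ge2$, the three terms of the last equation have $\nu_n$ equal to $pb_n-1$, $b_n$ and $p^2b_{n-1}$. The maximum must occur twice. This excludes $b_n=1/(p-1)$, so $pb_n-1>b_n$, and hence $pb_n-1=p^2b_{n-1}$. Therefore
$$\nu_1(y)=\frac p{p-1},\qquad \nu_n(y)=p\nu_{n-1}(y)+1,\qquad p^{-n}\nu_n(y)\longrightarrow\kappa .$$
In suitable coordinates on $\mathcal B$, the seminorm of the test matrix is thus $\kappa|a|_p$.

The image of $(1+1/p)|a|_p\,da\,dc$ under $ac$ equals the image of Haar measure on $\mathbb Z_p^4$ under $ac+zy$. Indeed, both have Fourier transform $\min(1,|\cdot|_p^{-2})$. Consequently
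$$\lim_n p^{1-6n}e_n=\int_{\mathcal B,\ \Delta\in I}\kappa|a|_p=\frac1{p-1}\operatorname{vol}\{w\in\mathbb Z_p^6:\Delta(w)\in I\}. \tag{5}$$

**Step 4: the vertical components.** Return to supersingular $A_k$, so that $\Lambda_W=\Lambda\otimes W$ has rank six. Following Ogus, put $K_j=M_0\cap\Phi^{-1}M_0\cap\dots\cap\Phi^{-j}M_0$.

The map $\Phi^j$ embeds $K_j/K_{j+1}$ in $M_0/M'$, which has length one. Also $K_{j+1}=K_j\cap\Phi^{-1}K_j$ and $K_j\supset\Lambda_W$. So the chain drops by length one at each step until it reaches a $\Phi$-stable lattice $K_s$, which must be $\Lambda_W$. In particular $s\geq 1$ and $[\Lambda^\vee:\Lambda]=p^{2s}$.

Choose $m_1\in K_{s-1}\setminus K_s$ and put $m_j=\Phi^{j-1}m_1$. Then $pm_j\in\Lambda_W$ for all $j$, and $m_j\in K_{s-j}\setminus K_{s-j+1}$ for $1\le j\le s$. Modulo $\Lambda_W$, we obtain the following $k$-bases:

- $m_1,\dots,m_{s-1}$ for $M'$;
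- $m_1,\dots,m_s$ for $M_0$;
- $m_0,\dots,m_s$ for $M'^\vee=M_0+\Phi^{-1}M_0$.

By duality, the functions $\tau_j(w)=p\,(w\cdot m_j)\bmod p$, for $0\le j\le s$, identify $\Lambda_W^\vee/M'$ with $k^{s+1}$. The subgroup
$$G=\{w\in\Lambda_W^\vee/M':(\Phi-1)w\in M_0\}$$
is given by $\tau_j=\tau_{j-1}^p$ for $1\le j\le s$. So it is parametrized by $\tau_1\in k$.

The map $w\mapsto p^nw$ embeds $G$ in the special fibre $\mathcal Z_k(k)$. To describe it, write $pw=(Va',x',y')$.

- Modulo $p$, the entries of $x'$ and $y'$ are linear combinations of $\tau_1,\dots,\tau_s$. In $y'$ the coefficient of $\tau_s$ is nonzero, since $\alpha_1\wedge\alpha_2\notin M'$.
- Modulo $p$, $a'$ is the $p$-th power of a linear combination of $\tau_0,\dots,\tau_s$. The coefficient of $\tau_0$ is nonzero, since $p^{-1}\beta_1\wedge\beta_2\in M'^\vee\setminus M_0$.

Only the last Witt components of $p^{n-1}(a',x',y')$ can be nonzero, and they are the $p^{n-1}$-th powers of these residues. They are therefore additive polynomials in $\tau=\tau_1^{p^{n-1}}$. The polynomial $a_{n-1}$ has nonzero linear term, and $\xi$ has degree $p^{s-1}$. Thus $G$ is identified with a closed subgroup $\mathbb G_a\subset\mathcal Z_k$ on which $\xi$ has degree $p^{s-1}$. The degree is the same on each coset. Since $\operatorname{Lie}\mathcal Z_k$ has dimension one, $\mathcal Z_k$ is smooth with identity component $G$.

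Suppose $v\in M'$ and $(\Phi-1)v=p^nm$ with $m\in M_0$. As $\Phi-1$ is surjective on $\Lambda_W^\vee$, we can write $m=(\Phi-1)w$ with $w\in\Lambda_W^\vee$. Then $w$ represents an element of $G$, and $v-p^nw\in\Lambda$. Hence the components of $\mathcal Z_k$ are the cosets $v+G$ with $v\in\Lambda/p^n\Lambda^\vee$. There are $p^{6n-2s}$ of them.

Put $\mu_n(v)=\mu(v+G)$. Since $\Lambda$ has mass $p^{-s}$, the first term of (4) equals
$$p^{6n-1}\int_{\Delta(v)\in I}\mu_n(v)\,dv .$$

**Step 5: $\mu_n(v)$ increases to $i(v)$.** Define $\mathcal Y_n$ over $R$ by omitting from $\Theta=0$ the zeroth Witt component $\vartheta$ of the first coordinate. Thus $\Theta=([\vartheta],0,0)$ on $\mathcal Y_n$. By Step 1, $\mathcal Y_n$ is smooth of relative dimension one at $v$. Its special fibre near $v$ is therefore $v+G$.

Let $\mathcal O_n$ be its local ring at $v$. Then $\mu_n(v)$ is the largest $j$ with $\vartheta\in t^j\mathcal O_n$. Truncation $\mathcal Y_{n+1}\to\mathcal Y_n$ preserves $\vartheta$, so $\mu_n\le\mu_{n+1}$.

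For finite $j\le i(v)$, write $\tilde v\equiv(pz',x,y)$ modulo $t^j$. Apply $S_j\to W(R_j)$ and set $a=Fz'$. This gives a point $v_j\in\mathcal Z(R_j)$ through $v$.

If $j=i(v)$, Lemma 4(a) lets us write $\tilde v\equiv(pz'+[c]t^j,x,y)$ modulo $t^{j+1}$, with $c\in k^\times$. Since $\sigma(t^j)=0$ in $S_{j+1}$, the same construction gives a point of $\mathcal Y_n(R_{j+1})$ with $\vartheta=ct^j\neq0$. Hence $\mu_n(v)\le i(v)$.

Conversely, let $j\le i(v)$ and $n>j$. Over $\mathcal O_n/t^j$, let $\delta=(a,x,y)$ be the tautological point minus $v_j$. Then $\Theta(\delta)=([\vartheta],0,0)$. We claim that $\delta$ vanishes in $W_{n-r}(\mathcal O_n/t^r)^6$ for $1\le r\le j$.

For $r=1$ this holds because $G$ involves only the last Witt components. Assume it for some $r<j$, and work in $W_{n-r}(\mathcal O_n/t^{r+1})$. There $F\delta=0$. Also $g_{11}a=0$, because $t\mid\mathrm{Ha}$ and $V(w)a=V(wFa)$ for all $w$. The first equation becomes $-Va=[\vartheta]$, which forces $\vartheta=0$ and $Va=0$. So $a$ vanishes in $W_{n-r-1}$, and the other equations show that $x$ and $y$ do too. This proves the claim.

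Taking $r=j$ gives $\vartheta\in t^j\mathcal O_n$, that is, $\mu_n(v)\ge j$. Monotone convergence in (4), together with (5), now proves (2).

**Step 6: finiteness and positivity.** The function $\|\cdot\|$ is ultrametric and homogeneous, and it vanishes on $\lambda$. By (2), the subgroup on which it is finite has full measure, so it is all of $U$.

Suppose $\|\cdot\|$ were zero. By monotonicity all $\nu_n(u)$ would vanish, so $U\subset W(\mathcal O_\Omega)^6$. Reduction would embed $U$ isometrically in $\Lambda$. But $U$ contains a totally isotropic plane. On the other hand, $\Lambda\otimes\mathbb Q$ is similar to $\operatorname{NS}(E\times E)\otimes\mathbb Q_p$ with $E$ supersingular. That space is the sum of a hyperbolic plane and an anisotropic quaternionic norm form, so it has Witt index one. This is a contradiction. ∎

## 4. Bounds for multiplicities

Return to the global setting. Let $\mathbb T$ be the Tate module of the étale quotient of $A[p^\infty]$ over the separable closure $K^s$. The connected–étale sequence is classified by a symmetric pairing
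$$q:\mathbb T\times\mathbb T\to\varprojlim_r K^{s\times}/(K^{s\times})^{p^r},$$
whose target is torsion-free. Fix a basis $e_1,e_2$ of $\mathbb T$. For $u\in\operatorname{End}(\mathbb T)$ put $q_u=q(ue_1,e_2)/q(e_1,ue_2)$.

Then $q_u=1$ exactly when $u$ comes from a self-adjoint endomorphism of $A[p^\infty]_{K^s}$, and that endomorphism is unique. The condition $q_u=1$ can be tested over the separable closure of any completion of $K$, since completions are separable over $K$.

**Lemma 6.** *If $q_u=1$, then $u\in\operatorname{NS}(A)\otimes\mathbb Z_p$.*

*Proof.* Descend $A$ and its endomorphisms to a global field. By de Jong [dJ, Thm. 2.6], an endomorphism of $A[p^\infty]_{K^s}$ fixed by an open subgroup of the Galois group lies in $\operatorname{End}(A)\otimes\mathbb Z_p$. In cases (I) and (II) this ring is $\operatorname{NS}(A)\otimes\mathbb Z_p$, so such an endomorphism is self-adjoint.

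In case (I), the Galois representation $\mathbb T\otimes\mathbb Q$ is irreducible. Indeed, the overconvergent Dieudonné isocrystal of $A$ is semisimple with endomorphism algebra $\operatorname{End}(A)\otimes\mathbb Q_p$ [Pá, Thms. 1.1, 1.2], so it is irreducible. By [DA, Thm. 1.2.2], every nonzero convergent subobject of an irreducible overconvergent $F$-isocrystal with constant slopes contains the part of least slope. So the unit-root part, which corresponds to the dual of $\mathbb T\otimes\mathbb Q$, is irreducible.

Let $\mathfrak n\subset\mathfrak{sl}_2(\mathbb Q_p)$ be the trace-zero part of the span of $\{u:q_u=1\}$, with the trace form. It is Galois stable. By de Jong's theorem it suffices to show that an open subgroup fixes it pointwise. This is clear if $\mathfrak n$ is zero or a nondegenerate line. We exclude the other possibilities.

If $\mathfrak n$ is a nondegenerate plane, take the commutator of the two endomorphisms given by a basis. It is nonzero, anti-self-adjoint, and Galois invariant up to sign. This is impossible.

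If $\dim\mathfrak n=3$, then $q=1$ and the connected–étale sequence splits. The splitting is unique, so the projector onto the étale part is Galois invariant. It is not self-adjoint, which is again impossible.

If $\mathfrak n$ is degenerate, its radical is spanned by a nilpotent $u$, whose kernel is a Galois stable line $\mathbb Q_pe$. So we are in case (II). The trace-zero part of $v_0$ lies in $\mathfrak n$ and is orthogonal to $u$, so it has $e$ as an eigenvector. Its two eigenspaces decompose $A[p^\infty]$ up to isogeny. The relation $q_u=1$ gives $q(e,e)=1$. Thus the connected–étale sequence of one factor splits, and we get the same contradiction. ∎

**Lemma 7.** *For each $P$ of good reduction there is $c_P$ such that, for all $r\geq 1$,*
$$i_P(v)\le c_P\,p^r\qquad\text{whenever }v\in L_P\setminus(L_\eta+p^rL_P).$$
*For ordinary $P$, the constant can be chosen independently of $P$, and $i_P(nv)=|n|_p^{-1}i_P(v)$.*

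*Proof.* Suppose $v\in\operatorname{NS}(A_P)\otimes\mathbb Z_p$ has $i_P(v)=\infty$. For each $j$, Lemma 4(b) shows that $v$ is a limit of classes lifting to $R_j$. By rigidity, $v$ lifts to a self-adjoint endomorphism of $A[p^\infty]$ over $R$. Lemma 6 then gives $v\in\operatorname{NS}(A)\otimes\mathbb Z_p$.

So in the compact group $(L_P/L_\eta)\otimes\mathbb Z_p$, the open subgroups $\{i_P\ge j\}$ have intersection zero. Choose $J_P>h_P$ with $\{i_P\ge J_P\}\subset p\,\{i_P>h_P\}$. By Lemma 4(c), in this group
$$i_P(v)\ge J_P\ \Longrightarrow\ v=pv'\ \text{ with }\ i_P(v)=p\,i_P(v')+h_P. \tag{6}$$
Iteration gives the first assertion. The formula for $i_P(nv)$ follows from Lemma 4(c) with $h=0$.

For uniformity, put $Q=\operatorname{End}(\mathbb T)/(\operatorname{NS}(A)\otimes\mathbb Z_p)$. By Lemma 6 and compactness, there is $r_0$ such that $q_u$ is nontrivial modulo $p^{r_0}$-th powers for all $u\in Q\setminus pQ$. Only finitely many classes modulo $p^{r_0}$-th powers occur. Represent each as $f^{p^a}$, where $a<r_0$, $df\ne0$, and $f$ lies in a fixed finite Galois extension $K'/K$.

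Discard the finitely many $P$ above which $K'/K$ ramifies or one of these $df/f$ has a zero or pole. At any remaining ordinary $P$, Serre–Tate theory [Kz] represents $q_u$ by an element of $1+tR$, and $i_P(v)=\operatorname{ord}(q_v-1)$. For $u\in Q\setminus pQ$, this element is $(q')^{p^a}$ with $dq'/q'=df/f$. Hence $\operatorname{ord}(q'-1)=1$ and $\operatorname{ord}(q_u-1)=p^a<p^{r_0}$.

It follows that $i_P(v)<p^{r_0+r}$ unless $v$ maps into $p^rQ$. Over $k$, the group $A_P[p^\infty]$ is the product of its étale part and the dual of that part. So a self-adjoint endomorphism of $A_P$ that is divisible by $p^r$ on $\mathbb T$ is itself divisible by $p^r$. Thus $v$ maps into $p^rQ$ only if $v\in L_\eta+p^rL_P$. The first assertion covers the discarded points. ∎

## 5. Borcherds products and their local orders

For a continuous function $f$ on a quadratic $\mathbb Z_\ell$-lattice, let $\operatorname{den}(f;D)$ be the density at $D\neq0$ of the image of $f\,dv$ under $\Delta$. It is continuous in $D\neq 0$, and this only requires $f$ to be continuous away from zero. Let $\delta_\ell(D)=\operatorname{den}(1;D)$ for the form $b^2-4ac-4zy$ on $\mathbb Z_\ell^5$, with mass one.

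Put $\epsilon_2=2$ and $\epsilon_\ell=1$ for odd $\ell$. Counting solutions modulo $\ell$, or modulo $8$ if $\ell=2$, gives the densities of primitive vectors:
$$\delta_\ell(D)-\ell^{-3}\delta_\ell(D/\ell^2)=\epsilon_\ell\,\frac{1-\ell^{-4}}{1-\chi_D(\ell)\ell^{-2}},\qquad \operatorname{den}(1_{\mathcal B\setminus p\mathcal B};D)=\epsilon_p\,\frac{1-p^{-2}}{1-\chi_D(p)p^{-1}} \tag{7}$$
for $D\equiv0,1\pmod 4$. For such $D>0$, set
$$\mathfrak S(D)=\frac{\pi^2}3D^{3/2}\prod_{\ell\ne p}\delta_\ell(D)\asymp D^{3/2}.$$

We recall the classical equation of the Humbert divisor. There is a weakly holomorphic form $\sum c(n)q^n=q^{-D}+O(1)$ of weight $-1/2$ in Kohnen's plus space, with integer coefficients [DJ]. For $T=(n,l,m)\in\mathbb Z^3$, write $\mathbf q^T=q_1^n\zeta^lq_2^m$ and $\Delta(T)=l^2-4nm$. Write $T>0$ if $m>0$, or $m=0<n$, or $m=n=0>l$. Put $d=\sqrt D$ if $D$ is a square, and $d=0$ otherwise. By [Bo] and [GN, Thm. 2.1], for a vector $\rho=(\rho_1,d,d^2)$ the product
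$$\Psi_D=\mathbf q^{\rho}\prod_{T>0}(1-\mathbf q^T)^{2c(-\Delta(T))} \tag{8}$$
is a holomorphic Siegel modular form of level one. Its divisor is the locus of pairs (surface, class $v$ with $\Delta(v)=D$), with $v$ and $-v$ both counted. By [vdG] and [BK], its weight is
$$w_D=c(0)=\mathfrak S(D)\,\delta_p(D).$$
For example, $w_1=10$, $w_4=70$ and $w_5=48$.

This description of the divisor holds over $\mathbb Z$. Indeed, the pairs form a finite unramified stack over $\mathcal A_2$, and the deformation locus of each $v$ is cut out by one equation [Oo1]. That equation is nonzero modulo $p$, by Serre–Tate theory and the density of the ordinary locus. So the divisor of pairs is flat. The divisor of $\Psi_D$ is flat too: its Fourier coefficients are coprime integers, and $\mathcal A_2\otimes\mathbb F_p$ is irreducible [FC]. The two agree in characteristic zero, hence everywhere.

For admissible $D$, we therefore have $\Psi_D(A)\ne0$, and at each point of good reduction
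$$\operatorname{ord}_P\Psi_D=\sum_{v\in L_P,\ \Delta(v)=D}i_P(v). \tag{9}$$

**Lemma 8.** *If $P$ is neither ordinary nor supersingular, then $\operatorname{ord}_P\Psi_D\ll D^{1+\varepsilon}$ for admissible $D$.*

*Proof.* *Good reduction.* Here $L_P$ has rank at most one. So (9) has at most two terms, each $O(\sqrt D)$ by Lemma 7.

At bad points we evaluate the Fourier–Jacobi or Fourier expansion on the degeneration data [FC, Chs. III–V].

*Toric rank one.* The data are an elliptic curve $E/R$, a point $z\in E(R)$, and a period $q_2$ of positive valuation. The factors of (8) with $m>0$ multiply to $1+\sum_{m\ge1}\psi_mq_2^m$. The $\psi_m$ are weakly holomorphic Jacobi forms with integer coefficients, so they are regular on the universal elliptic curve over $\mathbb Z$. This series thus evaluates to a unit.

The remaining part of (8) is $q_2^{d^2}$ times a power of the elliptic discriminant, multiplied by $\phi_{-2,1}(\tau,dz)$ if $d>0$. The standard Jacobi form $\phi_{-2,1}$ has divisor twice the zero section. So the order is zero if $d=0$. Otherwise it is $d^2\operatorname{ord}q_2$ plus twice the order of contact of $[d]z\ne0$ with the zero section.

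In the formal group of $E$, multiplication prime to $p$ preserves the order of contact. Since $E$ is generically ordinary, multiplication by $p$ sends a sufficiently large order $j$ to $pj+O(1)$. The order of contact is therefore $O(d)$.

*Toric rank two.* Now $q_1,\zeta,q_2\in k((t))^\times$ are the periods, and their valuation matrix $Y$ is positive definite. Put $\langle T,Y\rangle=nY_{11}+lY_{12}+mY_{22}$. For $\Delta(T)=D$ and $m>0$, we have
$$4m\langle T,Y\rangle=Y_{11}l^2+4Y_{12}lm+4Y_{22}m^2-DY_{11}.$$
Hence only finitely many factors of (8) have $\langle T,Y\rangle$ below a given bound, and the product converges. With both sums taken over $T>0$ satisfying $\Delta(T)=D$, we get
$$\operatorname{ord}_P\Psi_D=\operatorname{trop}(Y)+2\!\!\sum_{\langle T,Y\rangle=0}\!\!\operatorname{ord}(1-\mathbf q^T),\qquad \operatorname{trop}(Y):=\langle\rho,Y\rangle+2\sum\min(0,\langle T,Y\rangle).$$

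For any positive definite $Y$, the product shows that $\operatorname{trop}(Y)$ is the minimum of $\langle T,Y\rangle$ over the Fourier support of $\Psi_D$. That support is $\mathrm{GL}_2(\mathbb Z)$-invariant and consists of positive semidefinite forms. So $\operatorname{trop}$ is invariant, homogeneous and monotone.

The four matrices $Y_j=\left(\begin{smallmatrix}1&\pm1\\ \pm1&2\end{smallmatrix}\right),\left(\begin{smallmatrix}2&\pm1\\ \pm1&1\end{smallmatrix}\right)$ are equivalent to $1_2$ and have sum $6\cdot1_2$. Therefore
$$2\operatorname{trop}(1_2)=\operatorname{trop}\Big(\sum Y_j\Big)-\sum\operatorname{trop}(Y_j).$$
On the right, $\rho$ cancels, and $T$ contributes only if the $\langle T,Y_j\rangle$ take both signs. Such a $T$ is orthogonal to a point of the convex hull of the $Y_j$, so $|T|\ll\sqrt D$. The divisor bound applied to $4nm=l^2-D$ leaves $O(D^{1/2+\varepsilon})$ such $T$. Thus
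$$\operatorname{trop}(Y)\le\operatorname{tr}(Y)\operatorname{trop}(1_2)\ll D^{1+\varepsilon}.$$

The other sum has $O(D^\varepsilon)$ terms, since $Y^\perp$ is a definite binary lattice. To bound each term, let $X_1=\{T:\mathbf q^T\in1+tR\}$ and $X_0=\{T:\mathbf q^T=1\}$. The pairing $q$ of §4 is here the period pairing. So Lemma 6 bounds the rank of the kernel of $X_1\otimes\mathbb Z_p\to1+tR$ by $\operatorname{rank}L_\eta$. Endomorphisms act faithfully on the period lattice, so $\operatorname{rank}X_0\ge\operatorname{rank}L_\eta$.

As $X_1/X_0$ is torsion-free, $(X_1/X_0)\otimes\mathbb Z_p$ therefore embeds in $1+tR$. By compactness, $\operatorname{ord}(1-\mathbf q^T)$ is bounded on its elements not divisible by $p$. This order is multiplied by $p$ when $T$ is. Each term is therefore $O(|T|)=O(\sqrt D)$. ∎

**Lemma 9.** *Fix a positive definite integral form in five variables. A sphere of radius $X\ge1$ with arbitrary real centre contains $O(X^3)$ lattice points.*

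*Proof.* This is classical. Passing to the cosets of an orthogonal sublattice, assume the form is $\sum a_jn_j^2$. Let the centre be $(c_j)$. By positivity of the Fejér kernel, the count is $\ll\int_{-1}^1\prod_j|\theta_j(\alpha)|\,d\alpha$, where
$$\theta_j(\alpha)=\sum_n\exp\big((2\pi i\alpha-X^{-2})a_j(n-c_j)^2\big).$$
Write $\alpha=b/r+\beta$ with $(b,r)=1$, $r\le X$ and $|\beta|\le1/(rX)$. Poisson summation and the bound for Gauss sums give $\theta_j\ll Xr^{-1/2}(1+X^2|\beta|)^{-1/2}$, uniformly in $c_j$. So the integral is $\ll X^3\sum_r r^{-3/2}$. ∎

From now on, $E(D)$ denotes any error term of the size stated in Theorem 1.

**Lemma 10.** *For supersingular $P$ and admissible $D$,*
$$\operatorname{ord}_P\Psi_D=\mathfrak S(D)\Big(\frac{h_P}{p-1}\delta_p(D)-\operatorname{den}(\|\cdot\|_P;D)\Big)+E(D).$$

*Proof.* By Tate's theorem, $\operatorname{NS}(A_P)\otimes\mathbb Z_p=\Lambda$, and $L_P\otimes\mathbb Z_\ell$ has density $\delta_\ell$ for $\ell\neq p$. The integral bilinear form with $(v,v)=\Delta(v)$ has determinant $16p^{2s}$ on $L_P$. Give $L_P\otimes\mathbb Z_p$ mass $p^{-s}$, as in Theorem 5.

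Let $f$ be a finite linear combination of indicator functions of open sublattices of $L_P\otimes\mathbb Z_p$. The asymptotic formula for representations by quinary forms [Iw, Thm. 11.2] reads
$$\sum_{v\in L_P,\ \Delta(v)=D}f(v)=\mathfrak S(D)\operatorname{den}(f;D)+O_f(D^{1+\varepsilon}). \tag{10}$$
We show that $i_P$ has a continuous density at $D\neq0$, and that (10) holds for $f=i_P$ with error $E(D)$. Then (2) holds pointwise for the densities, and the lemma follows from (9).

*Case (I).* The function $i_P$ is locally constant away from zero, so its density is continuous. Extend it by zero outside the lattice, and put $f(v)=i_P(v)-p\,i_P(v/p)$ for $v\ne0$. By (6) and Lemma 4(c),
$$f(v)=\min\big(i_P(v),\,pJ_P+h_P\big)-p\min\big(i_P(v/p),\,J_P\big).$$
So (10) applies to $f$. Now use $i_P(v)=\sum_{r\ge0}p^rf(v/p^r)$. The main terms add up to $\mathfrak S(D)\operatorname{den}(i_P;D)$ by a change of variables. The total error is $\ll\sum_rp^r(D/p^{2r})^{1+\varepsilon}\ll D^{1+\varepsilon}$.

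*Case (II).* Formula (10) applies to $\min(i_P,J)$ for any integer $J$. We bound the contribution of the $v$ with $i_P(v)>J$. Vectors in $\mathbb Qv_0$ contribute $O(1)$.

For any other such $v$, write $v=av_0+p^rw$ with $r$ maximal and $0\le a<p^r$. Lemma 7 gives $J<i_P(v)\ll p^r$. The Gram determinant $\Delta(v_0)D-(v,v_0)^2$ is a positive multiple of $p^{2r}$. Hence $p^r\ll\sqrt D$. Also, for given $D$ and $r$, the integer $(v,v_0)$ is determined up to sign modulo $p^r$. This leaves $O(1)$ values of $a$.

For each $a$, the vector $w$ lies on a sphere of radius $\sqrt D/p^r$. By Lemma 9, the total contribution is
$$\ll\sum_{p^r\gg J}p^r\big(\sqrt D/p^r\big)^3\ll J^{-2}D^{3/2}.$$
Therefore
$$\operatorname{ord}_P\Psi_D=\mathfrak S(D)\operatorname{den}(\min(i_P,J);D)+O_J(D^{1+\varepsilon})+O(J^{-2}D^{3/2}).$$
Compare this for two values of $J$, along admissible $D\to\infty$ converging $p$-adically to a given nonzero discriminant. This shows that the continuous functions $\operatorname{den}(\min(i_P,J);\cdot)$ converge uniformly on $\mathbb Z_p\setminus\{0\}$. Their limit is a continuous density for $i_P$. Letting $D\to\infty$ and then $J\to\infty$ finishes the proof. ∎

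## 6. Proofs of the main results

### Proof of Theorem 1

Define $N^+(D)$ like $N(D)$, but allowing imprimitive $v$. Let $\omega$ be the Hodge line bundle of the semiabelian model over $C$. Then
$$\sum_P\operatorname{ord}_P\Psi_D=w_D\deg\omega,\qquad \sum_Ph_P=(p-1)\deg\omega .$$
In particular, $N^+(D)\ll D^{3/2}$ for all admissible $D$.

For $P$ not supersingular, (5) gives $\operatorname{den}(\|\cdot\|_P;D)=h_P\delta_p(D)/(p-1)$. Subtract the orders at the finitely many non-ordinary points, using Lemmas 8 and 10. By (9), this leaves
$$N^+(D)=\mathfrak S(D)\,\varrho(D)+E(D),\qquad \varrho(D)=\sum_P\operatorname{den}(\|\cdot\|_P;D).$$

By Lemma 7 and Möbius inversion,
$$N(D)=\sum_{f^2\mid D}\mu(f)\,|f|_p^{-1}N^+(D/f^2).$$
The error terms again sum to $E(D)$. In case (II) this follows by dominated convergence, as $\sum f^{-2}<\infty$. The densities are invariant under multiplication of $D$ by squares of units, so the main term factors as
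$$\frac{\pi^2}3D^{3/2}\big(\varrho(D)-p^{-2}\varrho(D/p^2)\big)\prod_{\ell\ne p}\big(\delta_\ell(D)-\ell^{-3}\delta_\ell(D/\ell^2)\big).$$
Since $\|pu\|_P=\|u\|_P/p$, the first bracket is $m(D)\operatorname{den}(1_{\mathcal B\setminus p\mathcal B};D)$. Substituting (7) and $\zeta(4)=\pi^4/90$ gives the stated formula.

It remains to bound $m(D)$. In cases (I) and (II), $A$ is not isotrivial, so $\deg\omega>0$ and some $h_P$ is positive. The corresponding seminorm is nonzero, by its definition or by Theorem 5.

View $\mathcal B$ as $M_2(\mathbb Z_p)/\mathbb Z_p$. A primitive element is conjugate to a companion matrix, so its $\mathrm{GL}_2(\mathbb Z_p)$-orbit is determined by its discriminant. The orbit spans $\mathcal B\otimes\mathbb Q$, since the adjoint representation is irreducible. The orbit mean of $\sum_P\|\cdot\|_P$ is thus a positive continuous function on the compact set $\mathcal B\setminus p\mathcal B$. ∎

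### Proof of Theorem 2

(a) By Lemma 7, the multiplicities of primitive classes at ordinary points are uniformly bounded. So Theorem 1 gives $\asymp D^{3/2}$ pairs.

Let $r_P$ be the minimum of $\sqrt\Delta$ on $L_P\setminus\{0\}$. The number of ordinary $P$ with $r_P\le r$ is at most $\sum_{D\le r^2}N^+(D)\ll r^5$.

An ordinary $L_P$ has rank at most three, and contains $\ll D^{1/2+\varepsilon}/r_P$ vectors of discriminant $D$. To see this, take a reduced basis of the lattice these vectors generate. Its members have lengths between $r_P$ and $O(\sqrt D)$. There are $O(\sqrt D/r_P)$ choices for the last coordinate. Each choice leaves a definite quadratic equation in at most two variables, with coefficients polynomially bounded in $D$. Such an equation has $O(D^\varepsilon)$ solutions.

If the pairs lie over $n$ points, ordering those points by $r_P$ gives
$$D^{3/2}\ll D^{1/2+\varepsilon}\sum_{j\le n}j^{-1/5}\ll D^{1/2+\varepsilon}n^{4/5}.$$
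This proves (a).

(b) For ordinary $P$, Lemma 7 shows that $\bar L_P=L_P/L_\eta$ is torsion-free. It has rank at most two. Give it the quotient Euclidean norm, for which $|w|^2\in\Delta(v_0)^{-1}\mathbb Z$. Put
$$\Sigma(X)=\sum_{P\text{ ordinary}}\ \sum_{w\in\bar L_P,\ 0<|w|\le X}i_P(w).$$

The lifts of $w\neq 0$ have discriminants $\Delta(v_0)(j+\theta)^2+|w|^2$ for $j\in\mathbb Z$, with a fixed $\theta\in[0,1)$. For $j\ge0$, consecutive values of $\sqrt{\Delta/\Delta(v_0)}$ differ by a number in $(0,1)$. So one of any two consecutive discriminants is admissible.

Summing $N^+(D)\ll D^{3/2}$ over admissible $D\ll X^2$ therefore gives $X\,\Sigma(X)\ll X^5$. Conversely, each $w$ has $O(X)$ lifts with $\Delta\le X^2$, so Theorem 1 gives $X\,\Sigma(X)\gg X^5$ for large $X$. Thus $\Sigma(X)\asymp X^4$.

Let $\bar r_P$ be the least length of a nonzero vector of $\bar L_P$. By the uniform bound in Lemma 7, the contribution of $P$ to $\Sigma(X)$ is
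$$\ll\sum_{r\ge0}p^r\big(X/(p^r\bar r_P)\big)^2\ll(X/\bar r_P)^2 .$$
There are at most $\Sigma(r)\ll r^4$ points with $\bar r_P\le r$. By dyadic summation, the points with $\bar r_P\le cX$ contribute $O(c^2X^4)$. Fix $c$ small. The remaining points contribute $\gg X^4$ in total and $O(1)$ each.

So $\asymp X^4$ points have $\bar r_P\le X$. The least discriminant on $L_P\setminus L_\eta$ is $\bar r_P^{\,2}+O(1)$, which gives the count. Finally, an ordinary abelian surface over $k$ of Picard rank at least three is isogenous to a square. ∎

### Proof of Corollary 3

Finite extensions and isogenies affect only the constants. So we may assume that $A_0$ is principally polarized and semistable, with all endomorphisms defined.

In case (I), the Galois conjugates of an ordinary point $P$ all contribute to $N^+(r_P^2)$. The place below $P$ thus has degree $O(r_P^3)$. Each conjugate carries $O((X/r_P)^3)$ nonzero classes with $\Delta\le X^2$. Hence one place contributes $O(X^3)$ to
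$$\sum_{d\le X}N(d^2)\gg X^4 .$$
So $\gg X$ places contribute. Each is split and has degree $O(X^3)$.

In case (II), each of the $\gg X^4$ points of Theorem 2(b) carries a class of admissible discriminant $O(X^2)$. It therefore has degree $O(X^3)$, and again we obtain $\gg X$ places. In both cases, take $X$ to be a small multiple of $n^{1/3}$.

By the classification of endomorphism algebras of abelian surfaces [Oo2], two cases remain. If the algebra is an indefinite quaternion algebra over $\mathbb Q$, possibly split, then every ordinary fibre has Picard rank at least three and is isogenous to a square.

Otherwise $A_0$ is isogenous to $E\times E_0$, with $E$ non-isotrivial and $E_0$ an ordinary curve over a finite field. For each large prime $\ell$, some curve $\ell$-isogenous to $E_0$ has endomorphism ring of index $\ell$ in $\operatorname{End}(E_0)$. Its $j$-invariant has degree $O(\ell)$ and is a value of $j(E)$. Different $\ell$ give different places, so there are $\gg n/\log n$ of degree at most $n$. ∎

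## References

[BK] J. Bruinier, M. Kuss, *Eisenstein series attached to lattices and modular forms on orthogonal groups*, Manuscripta Math. 106 (2001).

[BO] P. Berthelot, A. Ogus, *F-isocrystals and de Rham cohomology I*, Invent. Math. 72 (1983).

[Bo] R. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).

[CO] C.-L. Chai, F. Oort, *Hypersymmetric abelian varieties*, Pure Appl. Math. Q. 2 (2006).

[DA] M. D'Addezio, *Parabolicity conjecture of F-isocrystals*, Ann. of Math. 198 (2023); arXiv:2012.12879.

[dJ] A. J. de Jong, *Homomorphisms of Barsotti–Tate groups and crystals in positive characteristic*, Invent. Math. 134 (1998).

[DJ] W. Duke, P. Jenkins, *Integral traces of singular values of weak Maass forms*, Algebra Number Theory 2 (2008).

[FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.

[GN] V. Gritsenko, V. Nikulin, *Automorphic forms and Lorentzian Kac–Moody algebras II*, Internat. J. Math. 9 (1998).

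[Hu] R. Huang, *Densities of Picard rank jumps for K3 surfaces over global fields*, arXiv:2610.06888.

[Iw] H. Iwaniec, *Topics in Classical Automorphic Forms*, AMS, 1997.

[Ji] R. Jiang, *Splitting of almost ordinary abelian surfaces in families and the S-integrality conjectures*, arXiv:2304.07715.

[JS] R. Jiang, A. N. Shankar, *S-integrality for families of ordinary K3 surfaces and algebraicity theorems*, arXiv:2609.25703.

[JSY] R. Jiang, A. N. Shankar, Z. Yang, *Picard rank jumps for families of K3 surfaces in positive characteristic*, arXiv:2603.22678.

[Ka] E. Kani, *Elliptic curves on abelian surfaces*, Manuscripta Math. 84 (1994).

[Kz] N. Katz, *Serre–Tate local moduli*, in Lecture Notes in Math. 868, Springer, 1981.

[MST1] D. Maulik, A. N. Shankar, Y. Tang, *Reductions of abelian surfaces over global function fields*, Compos. Math. 158 (2022).

[MST2] D. Maulik, A. N. Shankar, Y. Tang, *Picard ranks of K3 surfaces over function fields and the Hecke orbit conjecture*, Invent. Math. 228 (2022).

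[Og] A. Ogus, *Supersingular K3 crystals*, Astérisque 64 (1979).

[Oo1] F. Oort, *Finite group schemes, local moduli for abelian varieties, and lifting problems*, Compositio Math. 23 (1971).

[Oo2] F. Oort, *Endomorphism algebras of abelian varieties*, in Algebraic Geometry and Commutative Algebra II, Kinokuniya, 1988.

[Pá] A. Pál, *The p-adic monodromy group of abelian varieties over global function fields of characteristic p*, arXiv:1512.03587.

[Ta] S. Tayou, *Picard rank jumps for K3 surfaces with bad reduction*, arXiv:2203.09559.

[vdG] G. van der Geer, *On the geometry of a Siegel modular threefold*, Math. Ann. 260 (1982).

[Zi] T. Zink, *The display of a formal p-divisible group*, Astérisque 278 (2002).
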